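\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[body={15.5cm,21cm}, top=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent \textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{The $L^2$ Norm of the Riesz Transform of a Measure in Codimension Less than One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the $s$-dimensional Riesz transform of a finite positive measure $\mu$ on $\R^d$, where $d\geq2$ and $d-1<s<d$. Under a weak growth condition, we prove that its squared $L^2(\mu)$ norm is comparable to the Wolff energy of $\mu$, with no error term. This extends an estimate of Mateu, Prat and Verdera for $0<s<1$. In the limiting case $s=d$, we obtain $\int f|Rf|^2dx\approx\int f^3dx$ for $f\geq0$. The lower bounds follow from a pointwise inequality outside the support, applied along a chain of obstacle problems which exhausts the measure.
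\end{abstract}

\textbf{Key words}: Riesz transform, Wolff energy, obstacle problem, fractional Laplacian

\textbf{MSC-classification}: 42B20, 31B15, 35R35

\section{Introduction}
Given a finite positive measure $\mu$ on $\R^d$ and a number $0<s<d$, the truncated $s$-dimensional Riesz transform of $\mu$ is
\[
R_\varepsilon\mu(x)=\int_{|x-y|>\varepsilon}\frac{x-y}{|x-y|^{s+1}}\,d\mu(y).
\]
Since the kernel is odd, lower bounds for $\|R_\varepsilon\mu\|_{L^2(\mu)}$ must rule out cancellation. For $d=2$ and $s=1$, Melnikov and Verdera \cite{MV} expressed the square of this norm through the Menger curvature of $\mu$, by symmetrizing the kernel over triples of points. The positivity of the symmetrized kernel became a basic tool in the study of analytic capacity and rectifiability.

Prat \cite{P} observed that the symmetrized kernel is also positive when $0<s<1$. On this basis, Mateu, Prat and Verdera \cite{MPV} proved, for such $s$ and for measures without atoms, that
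\begin{equation}\label{MPV}
\sup_{\varepsilon>0}\int|R_\varepsilon\mu|^2d\mu\approx\W(\mu):=\int\!\!\int_0^\infty\Big(\frac{\mu(B(x,r))}{r^s}\Big)^2\frac{dr}{r}\,d\mu(x).
\end{equation}
The quantity $\W(\mu)$ is called the Wolff energy. They deduced that the capacity associated with the Riesz kernel is comparable to a capacity from nonlinear potential theory.

The upper bound in \eqref{MPV} holds for every $s$ (see \cite{ENV10}), whereas the lower bound is false for integer $s$ because of flat measures. It is natural to ask whether \eqref{MPV} is true for non-integer $s>1$ and measures of $s$-dimensional growth. Here the symmetrized kernel changes sign (see \cite{F}, \cite{P}). The lower bound was obtained for natural measures on Cantor sets by Tolsa \cite{T} and by Eiderman and Volberg \cite{EV}, and for much more general measures on Cantor sets, with $d-1<s<d$, by Reguera and Tolsa \cite{RT}.

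For $d-1<s<d$, Eiderman, Nazarov and Volberg \cite{ENV14} showed that the Riesz transform of a nonzero $s$-dimensional measure cannot be bounded. Later, Jaye, Nazarov, Reguera and Tolsa \cite{JNRT} proved in the same range that, if $\mu$ has no atoms and the \emph{operator} $g\mapsto R_\varepsilon(g\mu)$ is bounded on $L^2(\mu)$ uniformly in $\varepsilon$, then $\W(\mu|_Q)\leq C\mu(Q)$ for all cubes $Q$. This settled the question about capacities in codimension less than one. For $s=d-1$, the corresponding results involve rectifiability and are due to Nazarov, Tolsa and Volberg \cite{NTV} and to D\k{a}browski and Tolsa \cite{DT}. As far as we know, the estimate \eqref{MPV} itself has remained open for general measures for every non-integer $s>1$.

In this paper, we prove \eqref{MPV} for $d-1<s<d$ and all finite measures satisfying a weak growth condition, which is necessary for $\W(\mu)$ to be finite. Together with \cite{MPV}, this answers the question in the plane. We also treat the limiting case $s=d$, in which $R$ is the classical vector Riesz transform and the estimate becomes
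\begin{equation}\label{cubic}
\int f|Rf|^2dx\approx\int f^3dx,\qquad f\geq0.
\end{equation}
On the line, \eqref{cubic} is the identity $3\int f(Hf)^2dx=\int f^3dx$ for the Hilbert transform, which follows from Cotlar's formula. We have not found the lower bound in the literature for $d\geq2$. The range $1<s<d-1$ is not covered by our method.

Put $\alpha=d+1-s\in(1,2)$, and let $I$ be the inverse of $\Lambda=(-\Delta)^{\alpha/2}$. The Riesz transform of a density $f$ is a multiple of $\nabla If$, which is $\Lambda$-harmonic outside the support of $f$. Thus it is easy to analyze away from the support, while the norm in \eqref{MPV} only sees the support. The argument has two stages, which address these two regions.

\textbf{Stage 1.} We replace $\W$ by a smooth cubic functional $\E$, with first variation $3Vf$. We show that $|\nabla If|^2-c_0Vf$ is $\Lambda$-subharmonic outside the support of $f$, for a constant $c_0>0$ which does not depend on $f$.

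\textbf{Stage 2.} By solving obstacle problems, we construct densities $f=f_0\geq f_1\geq\cdots\geq f_m=0$ such that $\nabla If_j=\nabla If$ on the support of $f_j$. Each layer $f_j-f_{j+1}$ acts like an equilibrium measure, so that the subharmonic function of Stage 1, formed with $f_{j+1}$, has a nonnegative integral against it. Summing over the layers gives $c_0\E(f)\leq3\int|\nabla If|^2f\,dx$.

The closest earlier works are related to ours as follows.

1) In \cite{JNRT}, the hypothesis concerns the operator and the conclusion depends on its norm. Here only the function $R_\varepsilon\mu$ is used, and no term involving the growth constant of $\mu$ appears. The theorem of \cite{JNRT} follows by restricting $\mu$ to cubes (Remark \ref{r-JNRT}).

2) The maximum principle for convex functions of the Riesz transform comes from \cite{ENV14}, where it is applied to one extremal measure. We keep the exact gain in the subharmonicity, and use it along a whole family of measures.

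3) The decomposition in Stage 2 is a discrete form of the representation of a weighted equilibrium measure as an integral of unweighted ones, due to Buyarov and Rakhmanov \cite{BR} for logarithmic potentials on the line. The vanishing of a gradient on the contact set of a fractional obstacle problem was recently used by Ouyang, Spector and Stockdale \cite{OSS} to prove a dimension-free weak type $(1,1)$ upper bound for $R$.

Section 2 collects the notation, some standard facts and the known upper bound. In Section 3, we state the main results and establish the pointwise estimate of Stage 1. Section 4 contains the construction of Stage 2 and the proofs of the main results.

\section{Preliminaries}
Throughout, $d\geq2$, $d-1<s<d$ and
\[
\alpha=d+1-s\in(1,2),\qquad\gamma=\alpha-1=d-s\in(0,1).
\]
We fix $\alpha_0<2$ with $\alpha\leq\alpha_0$. The letter $C$ denotes constants depending only on $d$ and $\alpha_0$; in particular, they stay bounded as $s\uparrow d$. Constants which may also depend on $s$ are written $C_s$. The following notation will be used.
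\begin{itemize}
\item $\D$ is the set of bounded measurable functions $f\geq0$ with compact support, and $\supp f$ is the support of the measure $f\,dx$;
\item $K(x)=x/|x|^{s+1}$, $\theta(x,r)=r^{-s}\mu(B(x,r))$ and $\Theta(r)=\|\theta(\cdot,r)\|_{L^2(\mu)}$, so that $\W(\mu)=\int_0^\infty\Theta(r)^2\,dr/r$;
\item $p_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$ and $P_t\mu=p_t*\mu$;
\item $\rho\geq0$ is a smooth radial function with integral one and support in $B(0,1)$, and $\rho_\varepsilon(x)=\varepsilon^{-d}\rho(x/\varepsilon)$.
\end{itemize}

The operator $\Lambda$ has symbol $|\xi|^\alpha$. Its inverse $I$ is the convolution with a positive multiple of $|x|^{\alpha-d}$. If $u$ is bounded on $\R^d$ and of class $C^2$ near $x$, then
\begin{equation}\label{Lambda}
\Lambda u(x)=c_{d,\alpha}\,\mathrm{p.v.}\!\int\frac{u(x)-u(y)}{|x-y|^{d+\alpha}}\,dy,\qquad C^{-1}\leq c_{d,\alpha}\leq C.
\end{equation}
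Consequently, for vector-valued $u$,
\begin{equation}\label{carre}
\Lambda|u|^2(x)=2u(x)\cdot\Lambda u(x)-c_{d,\alpha}\int\frac{|u(y)-u(x)|^2}{|x-y|^{d+\alpha}}\,dy.
\end{equation}
We refer to \cite{L} and \cite{S} for these formulas and for the next statement.

\begin{proposition}\label{basic}
Let $f\in\D$.
\begin{description}
\item[(i)] The function $If$ is nonnegative, of class $C^1$, and tends to $0$ at infinity. Its gradient is a nonzero constant multiple of $K*f$, belongs to $L^2\cap L^\infty$, and satisfies
\[
|\nabla If(x)-\nabla If(y)|\leq C_s\|f\|_\infty|x-y|^\gamma.
\]
\item[(ii)] Outside $\supp f$, the function $If$ is smooth, $\Lambda If=0$ and $\Lambda\nabla If=0$.
\end{description}
\end{proposition}

Indeed, the H\"older bound follows from $\int|K(x+h)-K(x)|dx=C_s|h|^\gamma$. The $L^2$ bound follows from Plancherel's theorem, since $2\gamma<d$.

The subordination formula $\Lambda p_1=\frac{\alpha/2}{\Gamma(1-\alpha/2)}\int_0^\infty(p_1-p_{1+\tau})\tau^{-1-\alpha/2}d\tau$ and scaling give
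\begin{equation}\label{kernel}
|\Lambda p_t(x)|\leq C(\sqrt t+|x|)^{-d-\alpha},\qquad|\nabla\Lambda p_t(x)|\leq C(\sqrt t+|x|)^{-d-\alpha-1}.
\end{equation}
From the explicit form of $p_t$, we have, for $f\in\D$,
\begin{equation}\label{harnack}
P_tf(y)\leq CP_{2t}f(0)\ \text{ if }|y|\leq\sqrt t,\qquad P_tf(0)\leq CP_\tau f(0)\ \text{ if }t\leq\tau\leq2t.
\end{equation}
We also need Hardy's inequality: if $b>0$, $a\in C^1[0,\infty)$ and $a(0)=0$, then
\begin{equation}\label{hardy}
\int_0^\infty a(t)^2t^{-1-b}dt\leq\frac{4}{b^2}\int_0^\infty a'(t)^2t^{1-b}dt.
\end{equation}

Let $\sigma(dt)=t^{\gamma-1}dt/\Gamma(\gamma)$ on $(0,\infty)$. This normalization gives
\begin{equation}\label{sigma}
\sigma(dt)\leq2t^{\alpha-2}dt,\qquad\sigma((0,T))=\frac{T^\gamma}{\Gamma(1+\gamma)}\leq2T^\gamma,\qquad\int e^{-\lambda t}\sigma(dt)=\lambda^{-\gamma}.
\end{equation}
For a finite measure $\mu$ and for $f\in\D$, define
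\[
\E(\mu)=\int\!\!\int_{\R^d}(P_t\mu)^3dx\,\sigma(dt),\qquad Vf=\int P_t\big[(P_tf)^2\big]\,\sigma(dt).
\]
For $f\in\D$, the norm $\|P_tf\|_\infty$ is bounded by a multiple of $\min(1,t^{-d/2})$. Hence $\E(f)<\infty$ and $Vf\in L^1\cap L^\infty$.

\begin{lemma}\label{WE}
Every finite measure $\mu$ satisfies $\W(\mu)\leq C_s\E(\mu)$.
\end{lemma}
\begin{proof}
If $|x-y|<r$, then $B(x,r)\subset B(y,2r)$. Averaging over such $y$, we get
\[
\int\mu(B(x,r))^2d\mu(x)\leq Cr^{-d}\int\mu(B(y,2r))^3dy\leq Cr^{2d}\int(P_{r^2}\mu)^3dy.
\]
Multiply by $r^{-2s-1}$, integrate in $r$, and put $t=r^2$.
\end{proof}

The upper bound in \eqref{MPV} is known. We recall its short proof for the reader's convenience.

\begin{theorem}[\cite{MPV}, \cite{ENV10}]\label{upper}
For every finite measure $\mu$ and every $\varepsilon>0$, we have $\|R_\varepsilon\mu\|_{L^2(\mu)}^2\leq C_s\W(\mu)$.
\end{theorem}
\begin{proof}
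We may assume that $\W(\mu)<\infty$, so that $\mu$ has no atoms. Put $K_\varepsilon=K\mathbf 1_{\{|x|>\varepsilon\}}$. Then $3\|R_\varepsilon\mu\|^2_{L^2(\mu)}$ is the integral with respect to $\mu^{\otimes3}$ of the symmetric function
\[
q(x,y,z)=K_\varepsilon(x-y)\cdot K_\varepsilon(x-z)+K_\varepsilon(y-z)\cdot\big(K_\varepsilon(y-x)-K_\varepsilon(z-x)\big).
\]
By symmetry, it is enough to integrate over $a:=|y-z|\leq b:=|x-y|\leq|x-z|$. The first term is at most $b^{-2s}\leq a^{1-s}b^{-s-1}$ in absolute value. The second vanishes if $a\leq\varepsilon$. If $a>\varepsilon$, no truncation is active and it is bounded by $Ca^{1-s}b^{-s-1}$. Splitting $a$ and $b$ dyadically, we obtain the bound
\[
C\int\sum_{i\leq j}2^{i-j}\theta(y,2^i)\theta(y,2^j)\,d\mu(y)\leq C\int\sum_j\theta(y,2^j)^2d\mu(y)\leq C\W(\mu).
\]
\end{proof}

\section{Riesz transform and Wolff energy}
We first state the assumptions and the main results. We then prove the estimates outside the support on which they rest.

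\subsection{Formulation of the main results}
We consider measures with the following properties.
\begin{description}
\item[(A1)] $\mu$ is a finite positive Borel measure on $\R^d$;
\item[(A2)] $\displaystyle\sup_{r>0}\int\Big(\frac{\mu(B(x,r))}{r^s}\Big)^2d\mu(x)<\infty$.
\end{description}

\begin{remark}\label{r-A2}
Condition (A2) holds whenever $\mu(B(x,r))\leq Ar^s$ for some $A$ and all $x,r$. It is also necessary for the Wolff energy to be finite. Indeed,
\[
\Theta(r)^2\leq C\int_r^{2r}\Theta(\tau)^2\frac{d\tau}{\tau},
\]
so that $\W(\mu)<\infty$ implies both (A2) and $\Theta(r)\to0$ as $r\to0$. Some such assumption is needed in the theorem below, as a Dirac mass shows.
\end{remark}

\begin{theorem}\label{main}
Let $d\geq2$ and $d-1<s<d$. There is a constant $C_s$, depending only on $d$ and $s$, such that every measure satisfying (A1) and (A2) obeys
\[
C_s^{-1}\W(\mu)\leq\liminf_{\varepsilon\to0}\int|R_\varepsilon\mu|^2d\mu\leq\sup_{\varepsilon>0}\int|R_\varepsilon\mu|^2d\mu\leq C_s\W(\mu).
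\]
These quantities are allowed to be infinite.
\end{theorem}

The supremum in (A2) does not enter the constant. In the limiting case, let $R=\nabla(-\Delta)^{-1/2}$.

\begin{theorem}\label{endpoint}
Let $d\geq2$. There is a constant $C_d$ such that every nonnegative $f\in L^3(\R^d)$ obeys
\[
C_d^{-1}\int f^3dx\leq\int f|Rf|^2dx\leq C_d\int f^3dx.
\]
\end{theorem}

\begin{remark}
In particular, a nonnegative $f\in L^3(\R^d)$ with $Rf=0$ almost everywhere on $\{f>0\}$ must vanish. An integrability assumption is needed here. The function $(1-|x|^2)^{-1/2}\mathbf 1_{\{|x|<1\}}$ is a multiple of the equilibrium density of the unit ball for $(-\Delta)^{-1/2}$ (see \cite{L}), so that its Riesz transform vanishes inside the ball.
\end{remark}

\subsection{Some a priori estimates}
The next lemma shows that, seen from a point outside the support, the oscillation of $\nabla If$ controls the size of $f$ at all scales.

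\begin{lemma}\label{key}
Let $f\in\D$, $F=\nabla If$ and $x\notin\supp f$. Then
\begin{equation}\label{key-ineq}
\int\!\!\int_{\R^d}\frac{(P_tf(y))^2}{(\sqrt t+|x-y|)^{d+\alpha}}\,dy\,\sigma(dt)\leq C\int_{\R^d}\frac{|F(y)-F(x)|^2}{|x-y|^{d+\alpha}}\,dy.
\end{equation}
\end{lemma}
\begin{proof}
We may take $x=0$. Set
\[
w_t=P_tf,\qquad G=F-F(0),\qquad D=\int|G(z)|^2|z|^{-d-\alpha}dz,\qquad\Phi_t=\nabla\Lambda p_t.
\]
Convolutions of two vector fields are taken with the scalar product. Since $\widehat F=i\xi|\xi|^{-\alpha}\widehat f$, $\widehat\Phi_t=i\xi|\xi|^\alpha e^{-t|\xi|^2}$ and $\int\Phi_t\,dx=0$, we have
\begin{equation}\label{dtw}
\partial_tw_t=\Phi_t*F=\Phi_t*G.
\end{equation}

\emph{Step 1. The values at the origin.} Let $a(t)=w_t(0)$. Since $f$ vanishes near $0$, this function extends smoothly to $t=0$ with $a(0)=0$. By \eqref{dtw}, \eqref{kernel} and the Cauchy--Schwarz inequality,
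\[
a'(t)^2\leq Ct^{-(\alpha+1)/2}\int\frac{|G(z)|^2}{(\sqrt t+|z|)^{d+\alpha+1}}\,dz.
\]
Apply \eqref{hardy} with $b=1-\alpha/2$. This yields
\begin{equation}\label{axis}
\int_0^\infty a(t)^2t^{\alpha/2-2}dt\leq C\int|G(z)|^2\int_0^\infty\frac{t^{-1/2}\,dt}{(\sqrt t+|z|)^{d+\alpha+1}}\,dz\leq CD.
\end{equation}

\emph{Step 2. The region $|y|\leq\sqrt t$.} By \eqref{harnack}, \eqref{sigma} and \eqref{axis}, its contribution to the left-hand side of \eqref{key-ineq} is at most
\[
C\int_0^\infty a(2t)^2\,t^{-\alpha/2}\,t^{\alpha-2}dt\leq CD.
\]

\emph{Step 3. The region $|y|>\sqrt t$.} For $k\in\mathbb Z$, let $A_k=\{2^{k-1}<|y|\leq2^k\}$ and $T_k=4^k$. The contribution of this region is at most
\begin{equation}\label{sum}
C\sum_k2^{-k(d+\alpha)}\int_0^{T_k}\!\!\int_{A_k}w_t(y)^2dy\,\sigma(dt).
\end{equation}
For $0<t<T_k$, put $\Phi_{t,k}=\int_t^{T_k}\Phi_\tau d\tau$. Let $G_k=G\mathbf 1_{\{|z|\leq2^{k+1}\}}$ and $G^k=G-G_k$. By \eqref{dtw},
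\[
w_t=w_{T_k}-\Phi_{t,k}*G_k-\Phi_{t,k}*G^k.
\]
We estimate the contributions of these three terms to \eqref{sum} separately.

By \eqref{harnack}, $w_{T_k}(y)\leq Ca(\tau)$ for $y\in A_k$ and $\tau\in[2T_k,4T_k]$. These intervals are disjoint. Using \eqref{sigma} and \eqref{axis}, we see that the first term contributes at most
\[
C\sum_kT_k^{\alpha/2-1}\inf_{[2T_k,4T_k]}a^2\leq C\int_0^\infty a(\tau)^2\tau^{\alpha/2-2}d\tau\leq CD.
\]

Next, $|\widehat{\Phi}_{t,k}(\xi)|\leq|\xi|^\gamma e^{-t|\xi|^2}$. By \eqref{sigma},
\[
\int_0^{T_k}|\widehat{\Phi}_{t,k}(\xi)|^2\sigma(dt)\leq|\xi|^{2\gamma}(2|\xi|^2)^{-\gamma}\leq1.
\]
By Plancherel's theorem, the second term contributes at most
\[
C\sum_k2^{-k(d+\alpha)}\int_{|z|\leq2^{k+1}}|G(z)|^2dz\leq CD.
\]

Finally, if $y\in A_k$ and $|z|>2^{k+1}$, then \eqref{kernel} gives $|\Phi_{t,k}(y-z)|\leq CT_k|z|^{-d-\alpha-1}$. The Cauchy--Schwarz inequality implies that
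\[
|\Phi_{t,k}*G^k(y)|^2\leq C\,2^{4k}\,2^{-k(\alpha+1)}\int_{|z|>2^k}\frac{|G(z)|^2}{|z|^{d+\alpha+1}}\,dz.
\]
Since $2^{-k(d+\alpha)}|A_k|\,\sigma((0,T_k))\leq C2^{k(\alpha-2)}$, the third term contributes at most
\[
C\sum_k2^k\int_{|z|>2^k}\frac{|G(z)|^2}{|z|^{d+\alpha+1}}\,dz\leq CD.
\]
This proves \eqref{key-ineq}.
\end{proof}

\begin{proposition}\label{subharmonic}
There is a constant $c_0>0$, depending only on $d$ and $\alpha_0$, with the following property. For every $f\in\D$, the function
\[
\Psi=|\nabla If|^2-c_0Vf
\]
belongs to $L^1\cap L^\infty$, is $\gamma$-H\"older continuous on $\R^d$, is of class $C^2$ outside $\supp f$, and satisfies $\Lambda\Psi\leq0$ outside $\supp f$.
\end{proposition}
\begin{proof}
The function $|\nabla If|^2$ has the stated regularity by Proposition \ref{basic}. Write $Vf=\int v_t\,\sigma(dt)$, where $v_t=P_t[w_t^2]$ and $w_t=P_tf$. We already know that $Vf\in L^1\cap L^\infty$. Moreover,
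\[
|v_t(x+h)-v_t(x)|\leq C\|w_t\|_\infty^2\,(|h|/\sqrt t)^\gamma,
\]
and $t^{-\gamma/2}\|w_t\|^2_\infty$ is $\sigma$-integrable. Hence $Vf$ is $\gamma$-H\"older continuous. For $j=1,2$, we have $|\nabla^jp_t|\leq Ct^{-j/2}p_{2t}$, and so
\[
|\nabla^jv_t(x)|\leq Ct^{-j/2}\|w_t\|_\infty\,w_{3t}(x).
\]
As $t\to0$, $w_{3t}(x)$ decays exponentially in $1/t$, locally uniformly outside $\supp f$. The right-hand side is therefore $\sigma$-integrable, locally uniformly in that set. It follows that $Vf$ is $C^2$ there and that $\Lambda Vf(x)=\int\Lambda v_t(x)\,\sigma(dt)$.

Let $x\notin\supp f$ and $F=\nabla If$. Since $\Lambda v_t=(\Lambda p_t)*w_t^2$, estimate \eqref{kernel} and Lemma \ref{key} give
\[
-\Lambda Vf(x)\leq C\int\frac{|F(y)-F(x)|^2}{|x-y|^{d+\alpha}}\,dy.
\]
On the other hand, $\Lambda F(x)=0$. By \eqref{carre}, the last integral equals $-c_{d,\alpha}^{-1}\Lambda|F|^2(x)$. Thus $\Lambda\Psi(x)\leq0$ if $c_0$ is small enough.
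\end{proof}

\section{Proof of the main results}
We now carry the information of Proposition \ref{subharmonic} over to the support. The mass of $f$ is removed in thin layers, in such a way that the Riesz transform does not change on the support of what remains.

\subsection{The obstacle problem}
\begin{lemma}\label{obstacle}
Let $f\in\D$ and $\delta>0$. There is a function $\eta$ such that $0\leq\eta\leq f$ and
\begin{equation}\label{compl}
I\eta\leq\delta\ \text{ on }\R^d,\qquad I\eta=\delta\ \text{ on }\supp(f-\eta).
\end{equation}
\end{lemma}
\begin{proof}
The set $\mathcal K=\{\zeta\in L^2:0\leq\zeta\leq f\text{ a.e.}\}$ is convex and weakly compact. The functional $\zeta\mapsto\int\zeta I\zeta\,dx-2\delta\int\zeta\,dx$ is convex and continuous on $\mathcal K$, so it has a minimizer $\eta$. This minimizer satisfies
\[
\int(I\eta-\delta)(\zeta-\eta)\,dx\geq0,\qquad\zeta\in\mathcal K.
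\]
Hence $I\eta\leq\delta$ almost everywhere on $\{\eta>0\}$, and $I\eta\geq\delta$ almost everywhere on $\{\eta<f\}$. By continuity, these inequalities hold on $\supp\eta$ and on $\supp(f-\eta)$, respectively.

It remains to apply Frostman's maximum principle, whose proof is short in this setting. If $\sup I\eta>\delta$, the supremum is attained at a point $x\notin\supp\eta$. As $I\eta$ tends to $0$ at infinity, \eqref{Lambda} gives $\Lambda I\eta(x)>0$. This contradicts Proposition \ref{basic}(ii).
\end{proof}

Such a layer integrates subharmonic functions with a definite sign.

\begin{lemma}\label{sweep}
Let $S$ be a nonempty compact set, and let $\eta\in\D$ satisfy $I\eta\leq\delta$ on $\R^d$ and $I\eta=\delta$ on $S$. Suppose that $\Psi\in L^1\cap L^\infty$ is $\gamma$-H\"older continuous, of class $C^2$ outside $S$, and satisfies $\Lambda\Psi\leq0$ outside $S$. Then $\int\Psi\eta\,dx\geq0$.
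\end{lemma}
\begin{proof}
In this proof, $M$ denotes constants which do not depend on $\varepsilon\in(0,1)$. Put $z=\delta-I\eta\geq0$. Every point of $S$ is a minimum point of $z$, so both $z$ and $\nabla z$ vanish on $S$. By Proposition \ref{basic}(i),
\begin{equation}\label{z}
0\leq z(x)\leq M\dist(x,S)^{1+\gamma}.
\end{equation}

Let $\Psi_\varepsilon=\rho_\varepsilon*\Psi$. We have $|\Lambda\rho_\varepsilon(y)|\leq M(\varepsilon+|y|)^{-d-\alpha}$, $\int\Lambda\rho_\varepsilon\,dy=0$ and $I\Lambda\rho_\varepsilon=\rho_\varepsilon$. Thus $\Lambda\Psi_\varepsilon=(\Lambda\rho_\varepsilon)*\Psi$ belongs to $L^1\cap L^\infty$, has integral zero, and satisfies $I\Lambda\Psi_\varepsilon=\Psi_\varepsilon$. By Fubini's theorem,
\[
\int\Psi_\varepsilon\eta\,dx=\int I\eta\;\Lambda\Psi_\varepsilon\,dx=-\int z\,\Lambda\Psi_\varepsilon\,dx.
\]
If $\dist(x,S)>2\varepsilon$, then $\Lambda\Psi_\varepsilon(x)=\rho_\varepsilon*(\Lambda\Psi)(x)\leq0$. At every point $x$,
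\[
|\Lambda\Psi_\varepsilon(x)|\leq\int|\Lambda\rho_\varepsilon(y)|\,|\Psi(x-y)-\Psi(x)|\,dy\leq M\varepsilon^{\gamma-\alpha}=M\varepsilon^{-1}.
\]
The $2\varepsilon$-neighbourhood of $S$ has uniformly bounded measure. Together with \eqref{z}, this gives $\int\Psi_\varepsilon\eta\,dx\geq-M\varepsilon^\gamma$. We conclude by letting $\varepsilon\to0$.
\end{proof}

\subsection{Uniform estimates of the layers}
Fix $f\in\D$ and $\delta>0$. Put $f_0=f$. Given $f_j$, let $\eta_j$ be the function provided by Lemma \ref{obstacle} for $f_j$ and $\delta$, and put $f_{j+1}=f_j-\eta_j$.

\begin{lemma}\label{chain}
The following statements hold.
\begin{description}
\item[(i)] On $\supp f_j$, we have $If_j=If-j\delta$ and $\nabla If_j=\nabla If$.
\item[(ii)] There is an integer $m$ such that $f_m=0$. In particular, $f=\sum_{j<m}\eta_j$.
\item[(iii)] There is a function $\omega$, depending only on $f$, $d$ and $s$, such that $\omega(\delta)\to0$ as $\delta\to0$ and, for all $j$,
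\[
\|\nabla If_j-\nabla If_{j+1}\|_\infty+\|Vf_j-Vf_{j+1}\|_\infty\leq\omega(\delta).
\]
\end{description}
\end{lemma}
\begin{proof}
By \eqref{compl}, $I\eta_j$ attains its maximum $\delta$ at every point of $\supp f_{j+1}$, so $\nabla I\eta_j=0$ there. Since $\supp f_{j+1}\subset\supp f_j$, (i) follows by induction. As $If_j\geq0$, the support of $f_j$ is empty once $j\delta>\|If\|_\infty$. This is (ii).

For (iii), note that $0\leq I\eta_j\leq\delta$ and $0\leq\eta_j\leq f$. Taylor's formula along segments of length $\sqrt\delta$ and Proposition \ref{basic}(i) give
\[
\|\nabla I\eta_j\|_\infty\leq\sqrt\delta+C_s\|f\|_\infty\delta^{\gamma/2}.
\]
Also, $P_t\eta_j=(\Lambda p_t)*I\eta_j$, so that $\|P_t\eta_j\|_\infty\leq C\delta t^{-\alpha/2}$ by \eqref{kernel}. Since $0\leq(P_tf_j)^2-(P_tf_{j+1})^2\leq2P_tf\cdot P_t\eta_j$, we get
\[
\|Vf_j-Vf_{j+1}\|_\infty\leq2\int\|P_tf\|_\infty\min\big(\|P_tf\|_\infty,\,C\delta t^{-\alpha/2}\big)\,\sigma(dt).
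\]
The right-hand side tends to $0$ with $\delta$ by dominated convergence.
\end{proof}

\subsection{The lower bound for bounded densities}
\begin{proposition}\label{density}
Let $c_0$ be the constant of Proposition \ref{subharmonic}. Every nonnegative $f\in L^1\cap L^\infty$ satisfies
\begin{equation}\label{lower}
c_0\,\E(f)\leq3\int|\nabla If|^2f\,dx.
\end{equation}
\end{proposition}
\begin{proof}
First let $f\in\D$, and use the chain constructed above. The inequality $a^3-b^3\leq3a^2(a-b)$ for $a\geq b\geq0$, the symmetry of $P_t$ and Lemma \ref{chain}(iii) give
\[
\E(f_j)-\E(f_{j+1})\leq3\int\eta_j\,Vf_j\,dx\leq3\int\eta_j\big(Vf_{j+1}+\omega(\delta)\big)dx.
\]
Apply Proposition \ref{subharmonic} to $f_{j+1}$, and then Lemma \ref{sweep} with $S=\supp f_{j+1}$ and $\eta=\eta_j$. We obtain
\[
c_0\int\eta_j\,Vf_{j+1}\,dx\leq\int\eta_j\,|\nabla If_{j+1}|^2dx.
\]
This is also true, trivially, when $f_{j+1}=0$. Since $\supp\eta_j\subset\supp f_j$, parts (i) and (iii) of Lemma \ref{chain} show that $|\nabla If_{j+1}|\leq|\nabla If|+\omega(\delta)$ on $\supp\eta_j$. Summing over $j<m$ and using part (ii), we arrive at
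\[
c_0\,\E(f)\leq3\int\big(|\nabla If|+\omega(\delta)\big)^2f\,dx+3c_0\,\omega(\delta)\int f\,dx.
\]
Letting $\delta\to0$ proves \eqref{lower} for $f\in\D$.

For general $f$, apply this to $f^n=f\mathbf 1_{B(0,n)}$. By monotone convergence, $\E(f^n)\to\E(f)$. For every $r>0$,
\[
\|K*(f-f^n)\|_\infty\leq C_sr^\gamma\|f\|_\infty+r^{-s}\|f-f^n\|_1.
\]
Hence $\nabla If^n\to\nabla If$ uniformly, and \eqref{lower} passes to the limit.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{endpoint}}
\begin{proof}[Proof of Theorem \ref{main}]
In view of Theorem \ref{upper}, only the first inequality has to be proved. We may assume that
\[
\ell:=\liminf_{\varepsilon\to0}\|R_\varepsilon\mu\|^2_{L^2(\mu)}<\infty.
\]
The function $\mu_\varepsilon=\rho_\varepsilon*\mu$ belongs to $L^1\cap L^\infty$. Since $s<d$, we have $|K*\rho_\varepsilon|\leq C_s\varepsilon^{-s}$. This bound, used for $|x-z|\leq4\varepsilon$, and the smoothness of $K$, used for $|x-z|>4\varepsilon$, show that
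\[
\big|K*\rho_\varepsilon(y-z)-K(x-z)\mathbf 1_{\{|x-z|>\varepsilon\}}\big|\leq\frac{C_s\,\varepsilon}{(\varepsilon+|x-z|)^{s+1}}\qquad\text{if }|x-y|\leq\varepsilon.
\]
Integrating with respect to $\mu(dz)$, we get
\[
|K*\mu_\varepsilon(y)-R_\varepsilon\mu(x)|\leq C_s\sum_{j\geq0}2^{-j}\theta(x,2^j\varepsilon)\qquad\text{if }|x-y|\leq\varepsilon.
\]
Put $e(\varepsilon)=\sum_{j\geq0}2^{-j}\Theta(2^j\varepsilon)$. Proposition \ref{density} and Minkowski's inequality yield
\[
\E(\mu_\varepsilon)\leq C_s\int\!\!\int|K*\mu_\varepsilon(y)|^2\rho_\varepsilon(y-x)\,dy\,d\mu(x)\leq C_s\big(\|R_\varepsilon\mu\|^2_{L^2(\mu)}+e(\varepsilon)^2\big).
\]
Let $\varepsilon\to0$ along a sequence which realizes $\ell$. Since $P_t\mu_\varepsilon\to P_t\mu$ pointwise, Lemma \ref{WE} and Fatou's lemma give
\begin{equation}\label{final}
\W(\mu)\leq C_s\Big(\ell+\limsup_{\varepsilon\to0}e(\varepsilon)^2\Big).
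\end{equation}
By (A2), the function $e$ is bounded, and so $\W(\mu)<\infty$. Remark \ref{r-A2} now shows that $\Theta(r)\to0$ as $r\to0$. Hence $e(\varepsilon)\to0$ by dominated convergence, and \eqref{final} becomes $\W(\mu)\leq C_s\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{endpoint}]
The operator $R$ is bounded on $L^3$. With H\"older's inequality, this gives the upper bound, and shows that $\int f|Rf|^2dx$ depends continuously on $f\in L^3$. It is therefore enough to prove the lower bound for nonnegative $f\in C_c^\infty(\R^d)$.

Take $\alpha_0=3/2$, so that $c_0$ depends only on $d$. The norm $\|P_tf\|_3$ is nonincreasing in $t$. For $\tau>0$ and $1<\alpha\leq3/2$, Proposition \ref{density} and \eqref{sigma} give
\[
c_0\,\frac{\tau^{\alpha-1}}{\Gamma(\alpha)}\,\|P_\tau f\|_3^3\leq3\int\big|\nabla(-\Delta)^{-\alpha/2}f\big|^2f\,dx.
\]
As $\alpha\downarrow1$, the functions $i\xi|\xi|^{-\alpha}\widehat f$ converge in $L^1$ to $i\xi|\xi|^{-1}\widehat f$. Thus $\nabla(-\Delta)^{-\alpha/2}f\to Rf$ uniformly. Letting first $\alpha\downarrow1$ and then $\tau\downarrow0$, we obtain $c_0\int f^3dx\leq3\int f|Rf|^2dx$.
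\end{proof}

\begin{remark}\label{r-JNRT}
Suppose that $\mu(B(x,r))\leq Ar^s$ for all $x,r$, and that the operators $g\mapsto R_\varepsilon(g\mu)$ have norm at most $M$ on $L^2(\mu)$. Applying Theorem \ref{main} to $\mu|_Q$ gives $\W(\mu|_Q)\leq C_sM^2\mu(Q)$ for every cube $Q$. It is well known that the growth bound follows from the operator bound when $\mu$ has no atoms. We thus recover the main theorem of \cite{JNRT}.
\end{remark}

The Wolff energy is monotone in the measure and involves only distances. Theorem \ref{main} transfers both properties to the norm of the Riesz transform, which gives the following comparison theorem.

\begin{theorem}
Let $\mu$ satisfy (A1) and (A2), and let $\nu$ be a positive measure. Assume that there are a Borel map $\varphi:\R^d\to\R^d$ and a number $L>0$ such that
\begin{description}
\item[(i)] $|x-y|\leq L|\varphi(x)-\varphi(y)|$ for all $x,y\in\R^d$;
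\item[(ii)] $\nu\leq\varphi_\#\mu$, where $\varphi_\#\mu$ is the image of $\mu$ under $\varphi$.
\end{description}
Then
\[
\sup_{\varepsilon>0}\|R_\varepsilon\nu\|_{L^2(\nu)}\leq C_sL^s\liminf_{\varepsilon\to0}\|R_\varepsilon\mu\|_{L^2(\mu)}.
\]
\end{theorem}
\begin{proof}
By (i) and (ii), $\nu(B(\varphi(x),r))\leq\mu(B(x,Lr))$ for all $x$ and $r$. Hence $\W(\nu)\leq L^{2s}\W(\mu)$. Apply Theorem \ref{upper} to $\nu$ and Theorem \ref{main} to $\mu$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BR} V. S. Buyarov, E. A. Rakhmanov, Families of equilibrium measures in an external field on the real axis, Sb. Math. 190 (1999).
\bibitem{DT} D. D\k{a}browski, X. Tolsa, The measures with $L^2$-bounded Riesz transform and the Painlev\'e problem, arXiv preprint (2024).
\bibitem{ENV10} V. Eiderman, F. Nazarov, A. Volberg, Vector-valued Riesz potentials: Cartan-type estimates and related capacities, Proc. Lond. Math. Soc. 101 (2010).
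\bibitem{ENV14} V. Eiderman, F. Nazarov, A. Volberg, The $s$-Riesz transform of an $s$-dimensional measure in $\R^2$ is unbounded for $1<s<2$, J. Anal. Math. 122 (2014).
\bibitem{EV} V. Eiderman, A. Volberg, $L^2$-norm and estimates from below for Riesz transforms on Cantor sets, Indiana Univ. Math. J. 60 (2011).
\bibitem{F} H. M. Farag, The Riesz kernels do not give rise to higher-dimensional analogues of the Menger--Melnikov curvature, Publ. Mat. 43 (1999).
\bibitem{JNRT} B. Jaye, F. Nazarov, M. C. Reguera, X. Tolsa, The Riesz transform of codimension smaller than one and the Wolff energy, Mem. Amer. Math. Soc. 266 (2020).
\bibitem{L} N. S. Landkof, Foundations of Modern Potential Theory, Springer, 1972.
\bibitem{MPV} J. Mateu, L. Prat, J. Verdera, The capacity associated to signed Riesz kernels, and Wolff potentials, J. Reine Angew. Math. 578 (2005).
\bibitem{MV} M. S. Melnikov, J. Verdera, A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs, Int. Math. Res. Not. (1995).
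\bibitem{NTV} F. Nazarov, X. Tolsa, A. Volberg, On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1, Acta Math. 213 (2014).
\bibitem{OSS} Y. Ouyang, D. Spector, C. B. Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$, arXiv:2608.18068 (2026).
\bibitem{P} L. Prat, Potential theory of signed Riesz kernels: capacity and Hausdorff measure, Int. Math. Res. Not. (2004).
\bibitem{RT} M. C. Reguera, X. Tolsa, Riesz transforms of non-integer homogeneity on uniformly disconnected sets, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{S} L. Silvestre, Regularity of the obstacle problem for a fractional power of the Laplace operator, Comm. Pure Appl. Math. 60 (2007).
\bibitem{T} X. Tolsa, Calder\'on--Zygmund capacities and Wolff potentials on Cantor sets, J. Geom. Anal. 21 (2011).
\end{thebibliography}
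\end{document}
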